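\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\ol}{\overline}
\newcommand{\e}{\varepsilon}
\newcommand{\cd}{\mathrm{coh\text{-}dim}_{Dol}}
\newcommand{\pr}[1]{\langle #1\rangle}

\begin{document}

\title[Affine stratifications of $M_g$]{Affine stratifications and the cohomological dimension of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
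\keywords{Moduli of curves, affine stratification, cohomological dimension, $q$-convexity}
\subjclass[2020]{14H10, 32G15, 32F10}

\begin{abstract}
Looijenga conjectured that the moduli space of smooth curves of genus $g\geq 2$ has a stratification with $g-1$ affine layers. We prove this in every characteristic, together with the version with marked points. Over $\CC$ it follows that the moduli space is a union of $g-1$ Stein open subsets and that its Dolbeault cohomological dimension is exactly $g-2$; the previous upper bound, due to Mondello, was $2g-2$. We first construct an affine morphism from a finite cover of the moduli space to $\PP^{g-2}$. We then show that any quasi-projective variety with a finite cover that is affine over $\PP^q$ has a stratification with $q+1$ affine layers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stratifications and cohomological dimension of $\M_{g,n}$}

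Let $g\geq 2$ and $n\geq 0$. We write $\M_{g,n}$ for the moduli stack of smooth curves of genus $g$ with $n$ distinct marked points and $M_{g,n}$ for its coarse space, and we put
\[
q_{g,n}=\begin{cases} g-2&\text{if }n=0,\\ g-1&\text{if }n>0.\end{cases}
\]
Over $\CC$, the Dolbeault cohomological dimension $\cd(\M_{g,n})$ is the largest degree in which some coherent analytic sheaf on $\M_{g,n}$ has non-zero cohomology. Looijenga asked whether it equals $q_{g,n}$. The main theorem of Mondello's paper \cite{Mo} bounds it by $q_{g,n}+g$.

Behind this question lies a geometric conjecture, also due to Looijenga: $M_{g,n}$ should have a stratification with $q_{g,n}+1$ affine layers (see \cite{RV} and \cite{AM}). Our main result proves it.

\begin{maintheorem}\label{A}
Let $q=q_{g,n}$. Over any algebraically closed field there are closed subsets
\[
M_{g,n}=X_0\supset X_1\supset\dots\supset X_q\supset X_{q+1}=\emptyset
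\]
such that every $X_j\setminus X_{j+1}$ is affine.
\end{maintheorem}

By \cite[\S4]{RV}, quasi-coherent sheaves on $M_{g,n}$ therefore have no cohomology above degree $q_{g,n}$, in any characteristic. In the analytic category we obtain the following.

\begin{maintheorem}\label{B}
Over $\CC$, the space $M_{g,n}$ is a union of $q_{g,n}+1$ Stein open subsets. The orbifold $\M_{g,n}$ has a smooth exhaustion function whose complex Hessian has at most $q_{g,n}$ non-positive eigenvalues at every point, and
\[
\cd(\M_{g,n})=q_{g,n}.
\]
In particular, neither the number of Stein open subsets nor the number of layers in Theorem \ref{A} can be lowered over $\CC$.
\end{maintheorem}

Theorem \ref{A} is the combination of two independent statements.

\begin{maintheorem}\label{C}
Over any algebraically closed field there is a finite surjective morphism $Y\to M_{g,n}$ such that $Y$ admits an affine morphism to $\PP^{q_{g,n}}$. In particular, $Y$ is a union of $q_{g,n}+1$ affine open subsets.
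\end{maintheorem}

\begin{maintheorem}\label{D}
Let $X$ be a quasi-projective variety, not necessarily normal or irreducible. Suppose that there are a finite surjective morphism $Y\to X$ and an affine morphism $Y\to\PP^q$. Then there are closed subsets $X=X_0\supset\dots\supset X_{q+1}=\emptyset$ such that every $X_j\setminus X_{j+1}$ is affine.
\end{maintheorem}

\begin{remark}
A still stronger conjecture of Looijenga predicts that $M_g$ itself is a union of $g-1$ affine open subsets. It was announced as a theorem in \cite{Lo98}, but the later literature treats it as open \cite{FPa,FPu}. We do not prove it. Theorem \ref{C} gives it on a finite cover, and Theorem \ref{B} gives it with ``Stein'' in place of ``affine''. In general an affine stratification does not yield an affine open cover of the same size \cite[\S4]{RV}.
\end{remark}

\subsection{Known results}

\subsubsection{Low genus}
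For $g\leq 5$, Fontanari and Looijenga \cite{FL} constructed affine stratifications of the complex variety $M_g$ with $g-1$ layers, and Fontanari and Pascolutti \cite{FPa} constructed covers by $g-1$ affine open subsets.

\subsubsection{Bounds in arbitrary genus}
Several consequences of the conjecture were already known. Diaz \cite{Di} proved that complete subvarieties of $M_g$ have dimension at most $g-2$. Harer \cite{Har} showed that the mapping class group has virtual cohomological dimension $4g-5$. Looijenga \cite{Lo95} proved the related vanishing of tautological classes in degree above $g-2$. Fullarton and Putman \cite{FPu} proved that $g-2$ is a lower bound for both the algebraic and the Dolbeault cohomological dimension. We know of no upper bound for the latter in arbitrary genus in the literature that improves on \cite{Mo}.

\subsubsection{Classical stratifications}
The Weierstrass flag has the predicted length, but Arbarello and Mondello \cite{AM} showed that its layers are almost never affine. Our stratification depends on general choices, and we give no modular description of it.

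\subsection{Strategy of the proof}

\subsubsection{A map to projective space}
As in \cite{Mo}, we first pass to a family with complete fibers over the moduli space. Ours is the square $X$ of the universal curve over a finite cover of $M_g$. Its fibers have dimension $2$, so it suffices to map a cover of $X$ affinely to $\PP^g$. Besides the tautological points $p_0,p_1$ we use auxiliary sections $p_2,\dots,p_s$, which pass through the nodes of the singular curves. The divisor $\sum a_i(p_i-p_0)$, with rapidly decreasing weights $a_i$, is a section of the relative Jacobian. We compose it with a fixed multivalued map from the Jacobian to $\PP^g$. Each index $i$ then provides a divisor supported on the boundary, and the maximum of these divisors is ample on the fibers of the map.

\subsubsection{Descent}
The image of an affine stratification under a finite map need not be affine. The difficulty already appears for a union $A_1\cup A_2$: a divisor removed from $A_2$ also removes a subset of higher codimension from $A_1$. That subset has to be enlarged to a divisor of $A_1$, which in turn leaves a trace on $A_2$, and so on. We index such divisors by words in the sheets $A_i$, and we construct them so that words without repeated letters suffice.

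\subsubsection{Sources of the ideas}
The fibers of our map imitate the loci on which a divisor supported on the marked points has a prescribed class. Such loci are used in \cite{Di,Lo95}, and they underlie the foliations of Grushevsky and Krichever \cite{GK}. Maxima of local functions are used for a similar purpose in \cite{Mo}. The pairing on dual graphs is the graph-theoretic part of N\'eron's local height pairing, as in Zhang \cite{Zh}. The uniform error terms in Section \ref{sec:cover} are modeled on the Silverman--Tate comparison of heights \cite{Sil}. The link between affineness and ample boundary divisors is due to Goodman \cite{Go}.

\subsection{Conventions}

The ground field is algebraically closed. A \emph{variety} is a reduced quasi-projective scheme, and a \emph{cover} is a finite surjective morphism. A \emph{compactification} of $X$ is a projective variety containing $X$ as a dense open subset; the complement of $X$ is its \emph{boundary}.

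Divisors are $\QQ$-Cartier $\QQ$-divisors, and $|D|$ is the support of $D$. Line bundles are written additively, rational multiples are allowed, and pull-back symbols are omitted. Curves on which degrees are computed are irreducible and complete. A \emph{valuation} on an irreducible projective variety is a divisorial valuation $\nu$ of its function field, and $\nu(D)$ is its value on a local equation of $D$. Every proper irreducible closed subset is the center of some valuation.

We often use Chevalley's theorem \cite[6.7.1]{EGA}: a variety with an affine cover, in the above sense, is affine. In particular, a finite union of closed affine subsets is affine.

\begin{definition}
For a variety $X$, let $\rho(X)$ be the least $q\geq 0$ such that some cover of $X$ admits an affine morphism to $\PP^q$.
\end{definition}

The following properties are immediate.
\begin{itemize}
\item[(R1)] $\rho(X)=0$ if and only if $X$ is affine.
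\item[(R2)] If $X'\to X$ is an affine morphism, then $\rho(X')\leq\rho(X)$, with equality for a cover.
\item[(R3)] If $X$ is a finite union of closed subsets $X_i$, then $\rho(X)=\max\rho(X_i)$.
\end{itemize}
Some general lemmas and an affineness criterion are collected in Appendix \ref{app}.

\section{Families of marked curves}

In this section we compare two pairings on divisors supported on sections. We then construct the family on which the proof of Theorem \ref{C} takes place.

\subsection{The pairing on a graph}

Consider a finite connected graph with edge lengths $\ell_e>0$, and let $d$ be its distance function. The Laplacian of a function $f$ on the vertices is
\[
\nabla^2f(v)=\sum_{e=vv'}\frac{f(v)-f(v')}{\ell_e}.
\]
For linear combinations $\alpha,\beta$ of vertices, both of degree zero, put
\[
[\alpha,\beta]=\sum_v\beta(v)f(v),\qquad\text{where }\nabla^2f=\alpha.
\]
This pairing is symmetric and bilinear, and subdividing edges does not change it.

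\begin{lemma}[Resistance and distance]\label{graph}
If the graph has at most $r$ edges, with $r\geq1$, then for all vertices $o,x,y$,
\[
0\leq[x-o,y-o]\leq[x-o,x-o],\qquad r^{-2}d(o,x)\leq[x-o,x-o]\leq d(o,x).
\]
\end{lemma}
\begin{proof}
We may assume $x\neq o$. Let $\nabla^2f=x-o$. The maximum principle gives $f(o)\leq f\leq f(x)$, which is the first claim.

Let $I_e$ be the absolute value of the slope of $f$ on $e$. If a set of vertices contains $x$ but not $o$, the signed slopes on the edges leaving it add up to $1$. Applied to the superlevel sets of $f$, this gives $I_e\leq 1$, and so $f(x)-f(o)\leq d(o,x)$. It also shows that $x$ is joined to $o$ by a path of edges with $I_e\geq 1/r$. Since $[x-o,x-o]=\sum I_e^2\ell_e$, the lower bound follows.
\end{proof}

\subsection{Marked families}

A \emph{marked family} over a normal irreducible projective variety $S$ is a generically smooth family of semistable curves of genus $g$, with finitely many sections $p_i$ contained in the smooth locus of the fibers. The sections may meet or coincide. For divisors $\alpha$ and $\beta=\sum b_ip_i$ of degree zero supported on the sections, put
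\[
\pr{\alpha,\beta}=-\sum b_i\,p_i^*\Oc(\alpha)\in\mathrm{Pic}(S).
\]
This is the negative of the Deligne pairing. It is symmetric and bilinear.

\'Etale locally near a point $x\in S$, the nodes $e$ of the fiber over $x$ have equations $uv=t_e$, with $t_e$ a function on the base. The dual graph at a nearby geometric point $y$ is obtained by contracting the edges with $t_e(y)\neq 0$. A valuation $\nu$ on $S$ determines a graph with lengths: the dual graph over the geometric generic point of its center, with $\ell_e=\nu(t_e)$. Each section determines a vertex, so we get a number $[\alpha,\beta]_\nu$. Two sections that determine different vertices are disjoint over the whole center of $\nu$.

\begin{lemma}[Comparison of the pairings]\label{pairings}
Let $E$ be an effective divisor on $S$ whose support is the locus of singular fibers.
\begin{itemize}
\item[(a)] Given $\alpha,\beta$, there is $K$ such that $|[\alpha,\beta]_\nu|\leq K\nu(E)$ for all $\nu$.
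\item[(b)] Suppose that on no singular fiber do $p_0,\dots,p_s$ lie on a single component. Then there is $c>0$ such that $\max_j[p_j-p_0,p_j-p_0]_\nu\geq c\,\nu(E)$ for all $\nu$.
\item[(c)] If $\alpha$ is principal on the generic fiber, then $\pr{\alpha,\beta}$ is the class of a divisor $V$ with $\nu(V)=[\alpha,\beta]_\nu$ for all $\nu$.
\end{itemize}
The constants in (a) and (b) remain valid after any base change $S'\to S$ whose image is not contained in $|E|$.
\end{lemma}
\begin{proof}
Cover $S$ by finitely many \'etale charts as above. Each $t_e$ vanishes only on $|E|$, so it divides a local equation of a multiple of $E$. Thus $\nu(t_e)$ is at most a fixed multiple of $\nu(E)$, and (a) follows from Lemma \ref{graph}.

For (b), let $\Gamma$ be a connected subgraph of the graph of a chart that contains the vertices of all the $p_j$. By hypothesis $\prod_{e\in\Gamma}t_e$ vanishes on $|E|$. By the Nullstellensatz, $\sum_{e\in\Gamma}\nu(t_e)\geq c'\nu(E)$ for a fixed $c'>0$. Taking for $\Gamma$ a union of shortest paths gives $\sum_jd(p_0,p_j)\geq c'\nu(E)$, and Lemma \ref{graph} applies. Both arguments rest on divisibility relations, which persist after base change.

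For (c), let $f$ be a rational function with divisor $\alpha$ on the generic fiber. There $1/f$ trivializes $\Oc(\alpha)$, so it induces a rational section of $\pr{\alpha,\beta}$. Let $V$ be the divisor of this section. To compute $\nu(V)$, pass to the strict henselization of the valuation ring and take the minimal resolution of the family. This subdivides the graph into edges of length $1$. If $m(v)$ is the order of $f$ along the component $v$, then $\nu(V)=\sum\beta(v)m(v)$. Intersecting $\mathrm{div}(f)$ with each component gives $\nabla^2m=\alpha$.
\end{proof}

\subsection{The square of the universal curve}

Choose a normal irreducible projective variety $\ol B$ with a finite surjective morphism to the stack $\ol\M_g$ \cite[16.6]{LMB}. Let $\Cc\to\ol B$ be its stable curve, and let $B\subset\ol B$ be the locus of smooth fibers.

By Lemma \ref{general}, there is a divisor in $\Cc$ that is finite over $\ol B$ and contains all the nodes of the fibers. By the same lemma there are finitely many ample divisors, each finite over $\ol B$, with no common point. By Lemma \ref{split}, all these divisors become unions of sections after we replace $\ol B$ by a cover. We thus obtain sections $p_2,\dots,p_s$ of $\Cc\to\ol B$ that \emph{pass through every node and take at least two values on every fiber}.

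Let $X=\Cc_B\times_B\Cc_B$. The curve over $X$ has two tautological sections $p_0,p_1$, in addition to $p_2,\dots,p_s$.

To compactify we use Hassett's proper stack of weighted stable curves, with positive weights of sum at most $1$ \cite{Has}. It parametrizes semistable curves with smooth, possibly coincident, marked points, such that every smooth rational component with only two nodes is marked. It is representable and projective over $\ol\M_g$. Hence, over any normal irreducible variety mapping to $B$, the pull-back of $\Cc$ with any finite set of sections extends to a marked family over some normal compactification. We always use this extension. Forgetting some sections contracts only chains of rational curves that carry none of the remaining sections. So both pairings are unaffected by adding sections.

Let $\ol X$ be such a compactification of $X$, and let $\omega$ be the relative dualizing sheaf. Put
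\[
\omega_i=p_i^*\omega,\qquad\delta_{ij}=p_i^*\Oc(p_j),\qquad u_j=p_j-p_0,\qquad\Lambda=2\omega_0+\delta_{01}.
\]
Then $\delta_{jj}=-\omega_j$ and
\begin{equation}\label{uu}
\pr{u_i,u_j}=\omega_0+\delta_{0i}+\delta_{0j}-\delta_{ij}.
\end{equation}

We need two published results, both valid in every characteristic.
\begin{itemize}
\item The relative dualizing sheaf of the universal curve over $\ol\M_g$ is nef. It has positive top self-intersection on every irreducible subvariety not contained in the boundary (Keel \cite[Theorem 0.4]{Ke}).
\item The augmented base locus of a nef line bundle $L$ on a projective variety is the union of the irreducible subvarieties $V$ with $\dim V>0$ and $L^{\dim V}\cdot V=0$ (Nakamaye's theorem, in the generality proved by Birkar \cite{Bi}).
\end{itemize}

\begin{proposition}[The basic family]\label{basic}
The following hold.
\begin{itemize}
\item[(a)] The locus of smooth fibers in $\ol X$ is $X$. The sections $p_0,\dots,p_s$ do not all coincide on any smooth fiber, and do not lie on a single component of any singular fiber.
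\item[(b)] The classes $\omega_i$, $\omega_0+\delta_{0i}$ and $\Lambda$ are nef.
\item[(c)] One can choose $\ol X$ so that $H=\Lambda-E$ is ample for some effective divisor $E$ with $|E|=\ol X\setminus X$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) The first claim holds because $X\to B$ is proper. The claim on smooth fibers holds by the choice of the sections. On a singular fiber, one section lies on a component that is contracted to a node of the stable model, and another section does not map to that node.

(b) The sheaf $\omega$ is pulled back from the stable model, so $\omega_i$ is nef. On a curve along which $p_i=p_0$, the class $\omega_0+\delta_{0i}$ is trivial. On any other curve $\delta_{0i}$ has non-negative degree.

(c) Let $V\subset\ol X$ be irreducible of dimension $d>0$ and meet $X$. Let $V'\subset\Cc$ be its image under $p_0$. If $\dim V'=d$, then $\omega_0^d\cdot V>0$ by Keel's theorem. Otherwise $V\to V'$ is generically the universal curve, and $\omega_0+\delta_{01}$ has degree $1$ on its general fiber. Then $\omega_0^{d-1}(\omega_0+\delta_{01})\cdot V>0$. In both cases $\Lambda^d\cdot V>0$ by (b). So the augmented base locus of $\Lambda$ misses $X$.

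We may assume that the boundary is the support of an effective divisor $E_0$. Let $A$ be ample. For large $m$, some multiple of $m\Lambda-A-E_0$ has no base point in $X$. On the normalized blow-up of its base ideal, $m\Lambda-A-E_0-G$ is nef, where $G$ is an effective boundary divisor and $-G$ is relatively ample. For small $\eta>0$ the class $A-\eta G$ is ample. Take $E=(E_0+(1+\eta)G)/m$.
\end{proof}

\section{An affine morphism on a finite cover}\label{sec:cover}

We keep $\ol X$, $E$ and $H$ as in Proposition \ref{basic}. Our aim is to show that $\rho(X)\leq g$.

\subsection{A cover of the Jacobian}

Let $J\to X$ be the relative Jacobian. Put $r=2g-1$, and let $\Cc^r_X$ be the $r$-th fiber power of the curve over $X$, with tautological sections $x_1,\dots,x_r$. The divisor
\[
\xi=x_1+\dots+x_r-rp_0
\]
defines a proper surjection $\Cc^r_X\to J$, all of whose fibers have dimension $g-1$. So the fibers of $\Cc^r_X\times\PP^g$ over $J$, and those over $X\times\PP^g$, are projective of dimension $r$. By Lemma \ref{general}, the intersection of $r$ general hypersurfaces of high degree is a cover of both. Let $Y$ be the normalization of a component that dominates $J$.

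Choose a normal compactification $\ol Y$, with a morphism to $\ol X\times\PP^g$, that carries the marked family with sections $p_i$ and $x_i$. The preimage of $X$ in $\ol Y$ is $Y$. Let $W$ be the hyperplane class of $\PP^g$.

On a fiber of $Y\to X$, the class $\pr{\xi,\xi}$ is numerically the pull-back of twice the theta divisor. Since $Y\to J$ is finite, $\pr{\xi,\xi}$ is relatively ample over $X$. Also, $Y\to X\times\PP^g$ is finite. Apply Lemma \ref{moving} to both maps, blow up the base ideals and normalize. We obtain a constant $K_0$ and effective boundary divisors $G,G_1,\dots,G_s\leq K_0E$ on $\ol Y$ such that
\begin{equation}\label{semi}
\pr{\xi,\xi}+K_0H-G\quad\text{and}\quad K_0(H+W)-\pr{\xi,u_j}-G_j\quad\text{are semiample.}
\end{equation}

\subsection{Weights and boundary divisors}

All the data above are now fixed. Given an integer $a\geq 2$, define weights by
\[
a_s=a,\qquad a_j=a_{j+1}^2\quad(1\leq j<s).
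\]
Then $\sum_{i\geq j}a_i\leq 2a_j$. Put $\alpha_{s+1}=0$ and, for $1\leq j\leq s$,
\[
\alpha_j=\sum_{i\geq j}a_iu_i,\qquad\beta_j=\sum_{1\leq i<j}a_iu_i+\tfrac12a_ju_j.
\]

Consider the tuples $(y_1,\dots,y_s)\in Y\times_X\dots\times_XY$ such that $\xi(y_j)$ is linearly equivalent to $\alpha_j$ for every $j$. They form a cover of $X$. Choose an irreducible component that dominates $X$, and let $S$ be the normalization of its closure in $\ol Y^s$. The first factor gives a morphism
\[
\mu:S\to\ol X\times\PP^g,
\]
and the preimage $S^\circ$ of $X$ is a cover of $X$.

\begin{lemma}[Boundary divisors]\label{psi}
There is a constant $K>0$, independent of $a$, and there are $\mu$-semiample divisors $\psi_1,\dots,\psi_s$ on $S$ such that
\begin{itemize}
\item[(a)] $\psi_j-\pr{\beta_j,u_j}+K(H+W)$ is nef;
\item[(b)] $\big|\nu(\psi_j)-[\beta_j,u_j]_\nu\big|\leq K\nu(E)$ for every valuation $\nu$ on $S$.
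\end{itemize}
In particular, $|\psi_j|$ is disjoint from $S^\circ$.
\end{lemma}
\begin{proof}
Write $\xi_j$ and $G^{(j)}$ for the pull-backs of $\xi$ and $G$ through the $j$-th factor. Pull $G_j$ and $W$ back through the first factor. The divisors $\alpha_j-\xi_j$ are principal on the generic fiber. So Lemma \ref{pairings}(c) gives divisors $V_j$ and $V'_j$ in the classes
\[
\pr{\alpha_1-\xi_1,u_j}\qquad\text{and}\qquad\pr{\alpha_j-\xi_j,\alpha_j+\xi_j}=\pr{\alpha_j,\alpha_j}-\pr{\xi_j,\xi_j}.
\]
Their values at $\nu$ are given by the same expressions with $[\ ,\ ]_\nu$ in place of $\pr{\ ,\ }$. Put
\[
\psi_j=V_j-G_j-\frac1{2a_j}\big(V'_j+G^{(j)}\big).
\]
Any symmetric bilinear form satisfies
\[
(\alpha_1,u_j)-\frac1{2a_j}(\alpha_j,\alpha_j)=(\beta_j,u_j)-\frac1{2a_j}(\alpha_{j+1},\alpha_{j+1}).
\]
Hence the class of $\psi_j$ is
\begin{equation}\label{class}
\pr{\beta_j,u_j}-\frac{\pr{\alpha_{j+1},\alpha_{j+1}}}{2a_j}+\big(-\pr{\xi_1,u_j}-G_j\big)+\frac{\pr{\xi_j,\xi_j}-G^{(j)}}{2a_j}.
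\end{equation}
The first two terms come from $\ol X$. The last two are $\mu$-semiample by \eqref{semi}. So $\psi_j$ is $\mu$-semiample.

Since $a_j=a_{j+1}^2$, the second term of \eqref{class} is a combination of the fixed classes $\pr{u_i,u_l}$ with coefficients of absolute value at most $1/2$. It therefore becomes nef after adding a multiple of $H$ that is independent of $a$. Together with \eqref{semi}, this proves (a).

The number $\nu(\psi_j)$ is obtained from \eqref{class} by replacing $\pr{\ ,\ }$ with $[\ ,\ ]_\nu$ and the divisors $G_j$, $G^{(j)}$ with their values at $\nu$. So (b) follows from $G,G_j\leq K_0E$ and from Lemma \ref{pairings}(a), applied to the fixed family over $\ol Y$.
\end{proof}

\subsection{Affineness of the fibration}

\begin{proposition}[The square of the universal curve]\label{square}
For large $a$, the morphism $\mu(S^\circ)\to\PP^g$ is affine. Hence $\rho(X)\leq g$.
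\end{proposition}
\begin{proof}
Let $c$ be given by Lemma \ref{pairings}(b) for the family over $\ol X$. Choose $a$ so that
\[
ac/2>(5^s+1)K\qquad\text{and}\qquad a/4\geq 5^sK.
\]
We check the three conditions of Proposition \ref{criterion} for the $\mu$-semiample divisors
\[
\phi_j=5^{-j}\psi_j-KE\qquad(1\leq j\leq s).
\]

\emph{Condition} (a). If the center of $\nu$ meets $S^\circ$, then all $\nu(\phi_j)$ vanish. Otherwise rescale $\nu$ so that $\nu(E)=1$, and put $b_j=[\beta_j,u_j]_\nu$. By Lemma \ref{graph}, $b_j\geq\frac a2[u_j,u_j]_\nu$. So $b_j\geq ac/2$ for some $j$, and then $\nu(\phi_j)>0$ by Lemma \ref{psi}(b).

\emph{Condition} (b). Let $\nu(E)=1$, and let $j$ maximize $\nu(\phi_j)$. Then $\nu(\psi_j)>5^jK$. We claim that the vertex of $p_j$ differs from the vertices of $p_0,\dots,p_{j-1}$.

If it equals the vertex of $p_0$, then $b_j=0$. This gives $\nu(\psi_j)\leq K$, a contradiction. If it equals the vertex of $p_i$ with $1\leq i<j$, then Lemma \ref{graph} gives
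\[
b_j\leq\sum_{l<i}a_l[u_l,u_i]_\nu+2a_i[u_i,u_i]_\nu\leq 4b_i.
\]
Thus $\nu(\psi_j)\leq 4\nu(\psi_i)+5K$. As $\nu(\psi_j)>25K$, we get $0<\nu(\psi_j)<5\nu(\psi_i)$. So $\nu(\phi_j)<\nu(\phi_i)$, again a contradiction. This proves the claim.

Let $C$ be a vertical curve in the center of $\nu$. By the claim, $\delta_{ij}\cdot C=0$ for $0\leq i<j$. So \eqref{uu} gives
\[
\pr{\beta_j,u_j}\cdot C=\sum_{1\leq i<j}a_i(\omega_0+\delta_{0i})\cdot C+\frac{a_j}2(\omega_0+\omega_j)\cdot C.
\]
All the classes on the right are nef, and $\delta_{01}\cdot C=0$ if $j=1$. Therefore
\begin{equation}\label{key}
\pr{\beta_j,u_j}\cdot C\geq\frac a4\,\Lambda\cdot C.
\end{equation}
Now use Lemma \ref{psi}(a), the equality $E=\Lambda-H$ and the nefness of $\Lambda$:
\[
\phi_j\cdot C\geq 5^{-j}\Big(\frac a4\Lambda-KH\Big)\cdot C-K(\Lambda-H)\cdot C\geq\frac45K\,H\cdot C.
\]

\emph{Condition} (c). Let $C\subset S^\circ$ be a vertical curve. Then $\Lambda\cdot C=H\cdot C$, and all the $\psi_j$ have degree zero on $C$. Let $j\geq1$ be the least index such that $p_j$ is not identically equal to $p_0$ along $C$. It exists by Proposition \ref{basic}(a). Then $\delta_{0j}\cdot C\geq 0$ and
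\[
\pr{\beta_j,u_j}\cdot C=\frac{a_j}2(\omega_0+\omega_j+2\delta_{0j})\cdot C.
\]
If $j>1$, we also have $\Lambda\cdot C=\omega_0\cdot C$. So \eqref{key} holds in either case. Lemma \ref{psi}(a) gives $0\geq(a/4-K)H\cdot C$, and hence $H\cdot C=0$.

Thus $\mu(S^\circ)$ is affine over $\PP^g$. It is a cover of $X$ because $S^\circ$ is.
\end{proof}

It remains to remove the two tautological points.

\begin{lemma}[Families of complete curves]\label{cut}
Let $T'\to T$ be a proper surjective morphism of non-empty varieties, all of whose fibers have dimension $1$. Then $\rho(T)\leq\rho(T')-1$.
\end{lemma}
\begin{proof}
Replacing $T'$ by a cover, we may assume that there is an affine morphism $z:T'\to\PP^q$ with $q=\rho(T')$. It is finite on the fibers of $T'\to T$, so $q\geq 1$. By Lemma \ref{general}, a general hypersurface $\Sigma\subset\PP^q$ of high degree meets the image of every fiber in a finite set, and this set is non-empty. So $z^{-1}(\Sigma)$ is a cover of $T$. It is affine over $\Sigma$, and $\Sigma$ is finite over $\PP^{q-1}$.
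\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Proposition \ref{square} and Lemma \ref{cut} give $\rho(\Cc_B)\leq g-1$ and $\rho(B)\leq g-2$. These varieties are covers of $M_{g,1}$ and $M_g$. For $n\geq 1$ the forgetful morphism $M_{g,n+1}\to M_{g,n}$ is affine. The result follows from (R2).
\end{proof}

\section{Descending to a stratification}

Theorem \ref{D} will follow by induction from the next statement, whose proof occupies this section. The notation of the previous two sections is no longer in use.

\begin{proposition}[Removing one layer]\label{layer}
Let $X$ be a variety with $\rho(X)\leq q$, where $q\geq 1$. Then there is an affine open subset $U\subset X$ with $\rho(X\setminus U)\leq q-1$.
\end{proposition}

\subsection{Sheets}

\begin{lemma}[Reduction to a union of sheets]\label{sheets}
It suffices to prove Proposition \ref{layer} when $X$ is a union of closed subsets $A_1,\dots,A_d$ and there are morphisms $z_i:X\to\PP^q$ with $z_i|_{A_i}$ affine.
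\end{lemma}
\begin{proof}
Let $Y\to X$ be a cover that is affine over $\PP^q$. By Chevalley's theorem we may replace $Y$ by its image in $X\times\PP^q$. Embed $X$ as a closed subset of an open subset $T$ of a projective space. By Lemma \ref{general}, there are $q$ hypersurfaces in $T\times\PP^q$ that contain $Y$ and whose intersection is finite over $T$. Every component of this intersection has dimension at least $\dim T$, so it dominates $T$.

By Lemma \ref{split}, the intersection becomes the union of the graphs of morphisms $z_i:T'\to\PP^q$ over some cover $\pi:T'\to T$. Moreover, a finite group acts on $T'$ over $T$, transitively on the fibers of $\pi$. Put
\[
X'=\pi^{-1}(X),\qquad A_i=\{x\in X':(\pi(x),z_i(x))\in Y\}.
\]
Then $X'=\bigcup A_i$. Each $A_i$ is finite over $Y$, so $z_i|_{A_i}$ is affine.

Suppose that $U'\subset X'$ is an affine open subset with $\rho(X'\setminus U')\leq q-1$. The intersection of its translates has the same two properties, by (R3). It is the preimage of an open subset $U\subset X$, which has them too by Chevalley's theorem and (R2).
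\end{proof}

From now on $X$ is as in Lemma \ref{sheets}.

\begin{lemma}[A common compactification]\label{compact}
There is a compactification $\ol X$ to which all the $z_i$ extend, with effective divisors $D_i$ such that $|D_i|=\ol X\setminus X$ and $D_i$ is $z_i$-ample on the closure $\ol A_i$.
\end{lemma}
\begin{proof}
Start from a compactification to which the $z_i$ extend and whose boundary is the support of an effective Cartier divisor $E$. Let $L$ be an ample line bundle on it.

The sheaf $\bigcup_m\Oc_{\ol A_i}(mE-L)$ is the direct image of $\Oc_{A_i}(-L)$, and it is $z_i$-generated. Indeed, over an affine open subset of $\PP^q$, the part $A$ of $A_i$ is affine. For any affine open subset $O$ of $\ol A_i$, the map $\Oc(O)\otimes\Oc(A)\to\Oc(O\cap A)$ is then surjective.

So, for large $m$, the relative sections of $\Oc_{\ol A_i}(mE-L)$ generate a subsheaf containing $\Oc_{\ol A_i}(E-L)$. In other words, the relative base ideal contains $\Oc_{\ol A_i}(-(m-1)E)$. Take the preimages of these $d$ ideals in $\Oc_{\ol X}$ and blow up their product. They become $\Oc(-G_i)$ with $0\leq G_i\leq(m-1)E$, and $mE-L-G_i$ is $z_i$-generated on the new closure of $A_i$. For small $\eta>0$ the class $L-\eta\sum_lG_l$ is ample. Take $D_i=mE-G_i-\eta\sum_lG_l$, with $\eta$ so small that $D_i\geq E/2$.
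\end{proof}

\subsection{Correspondences and chains}

Fix a very ample line bundle $H$ on $\ol X$. We now make three choices, each by means of Lemma \ref{general}.

First, choose a vector $f$ of $q$ forms of the same positive bidegree on $\PP^q\times\PP^q$, whose common zero locus is finite over both factors. Put
\[
v_i(x,w)=f(z_i(x),w),\qquad\Delta_i=\{(x,w)\in\ol A_i\times\PP^q:v_i(x,w)=0\}.
\]
Then $\Delta_i$ is a cover of $\ol A_i$. The fibers of the projection $\Delta_i\to\PP^q$ are finite unions of fibers of $z_i|_{\ol A_i}$, so $D_i$ is ample on them. We denote by $W$ the hyperplane class in the variable $w$. After rescaling the $D_i$, there are $m,b\geq 1$ such that, for all $i$ and $l$,
\begin{equation}\label{Di}
D_i+mW-H\ \text{ is nef on }\Delta_i,\qquad D_i\leq bD_l.
\end{equation}

Second, choose a vector $M$ of $q$ sections of a power of $H\boxtimes\Oc(1)\boxtimes\Oc(1)$ whose zero locus
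\[
\Omega=\{(x,\zeta,w):M(x,\zeta,w)=0\}\subset\ol X\times\PP^q\times\PP^{q-1}
\]
is finite over both $\ol X\times\PP^q$ and $\ol X\times\PP^{q-1}$. For each $x$, the image $T_x\subset\PP^q$ of the fiber $\Omega_x$ is a proper closed subset.

Third, the $q$ entries of $M(x,\zeta,v_i(x,w))$ are sections of an ample line bundle on $\ol X\times\PP^q\times\PP^q$. Raise them to a high power, and add general sections that vanish over $\ol A_i$. The common zero locus $\Psi_i$ of the resulting $q$ sections has the following properties.
\begin{itemize}
\item[($\Psi$1)] For $x\notin\ol A_i$, the fiber of $\Psi_i$ over $x$ is finite over both factors of $\PP^q\times\PP^q$.
\item[($\Psi$2)] For $x\in\ol A_i$, we have $(x,\zeta,w)\in\Psi_i$ if and only if either $(x,w)\in\Delta_i$, or $v_i(x,w)\neq0$ and $(x,\zeta,[v_i(x,w)])\in\Omega$.
\end{itemize}

In particular, the projection $(x,\zeta,w)\mapsto(x,w)$ is finite on $\Psi_i$ over the complement of $\Delta_i$. Let $W'$ be the hyperplane class in the variable $\zeta$. By Lemma \ref{moving}, there is an integer $K>0$ with the following property.
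\begin{itemize}
\item[($\Psi$3)] The line bundle $K(H+W)-W'$ has no base point on $\Omega$. On $\Psi_i$, its base points lie over $\Delta_i$.
\end{itemize}

Only now do we choose an integer $N\geq\dim X$, so large that
\[
\e:=K/N\leq\min\{1/(4m),\,1/b\}.
\]
Let $\theta_1,\dots,\theta_d$ be general endomorphisms of $\PP^q$ given by forms of degree $N$.

\begin{definition}
A \emph{word} is a sequence $I=(i_1,\dots,i_k)$ of distinct elements of $\{1,\dots,d\}$, with $k\geq 1$. An \emph{$I$-chain} is a point $(x,w_1,\dots,w_{k+1})$ of $\ol X\times(\PP^q)^k\times\PP^{q-1}$ such that
\begin{itemize}
\item[(C1)] $(x,w_1)\in\Delta_{i_1}$;
\item[(C2)] $(x,\theta_{i_{j-1}}(w_{j-1}),w_j)\in\Psi_{i_j}$ for $2\leq j\leq k$;
\item[(C3)] $(x,\theta_{i_k}(w_k),w_{k+1})\in\Omega$.
\end{itemize}
We denote by $F_I$ the projective variety of $I$-chains, by $Y_I$ its image in $\ol X\times\PP^{q-1}$, and by $Z_I\subset\ol A_{i_1}$ its image in $\ol X$.
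\end{definition}

There are finitely many words. We will show that
\[
U=X\setminus\bigcup_IZ_I
\]
satisfies Proposition \ref{layer}.

\subsection{The open layer}

\begin{lemma}[Traces on the sheets]\label{traces}
Every point of $Z_I\cap\ol A_i$ lies in $Z_{I'}$ for some word $I'$ that begins with $i$.
\end{lemma}
\begin{proof}
Let $(x,w_1,\dots,w_{k+1})$ be an $I$-chain with $x\in\ol A_i$. There is nothing to prove if $i=i_1$.

Suppose that $i$ does not occur in $I$. Choose $w_0$ with $(x,w_0)\in\Delta_i$. Since $(x,w_1)\in\Delta_{i_1}$, property ($\Psi$2) gives $(x,\theta_i(w_0),w_1)\in\Psi_{i_1}$. So $x\in Z_{(i,i_1,\dots,i_k)}$.

Suppose that $i=i_j$ with $j\geq 2$. If $(x,w_j)\in\Delta_i$, then $x\in Z_{(i_j,\dots,i_k)}$. Otherwise, by ($\Psi$2), the point $(x,w_1,\dots,w_{j-1},[v_i(x,w_j)])$ is a chain for the word $(i_1,\dots,i_{j-1})$. This word does not contain $i$, so the previous case applies.
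\end{proof}

\begin{lemma}[Affineness of the open layer]\label{open}
The open subset $U$ is affine.
\end{lemma}
\begin{proof}
Over $\ol A_{i_1}$, the $I$-chains are defined by $q(k+1)$ multihomogeneous equations on $(\PP^q)^k\times\PP^{q-1}$, a variety of dimension $q(k+1)-1$. The coefficients of each equation are sections of a nef line bundle on $\ol X$. For the last equation this line bundle is ample.

Consider the affine space of all systems with these multidegrees. The systems that have a solution form an irreducible closed subset. If the last equation is omitted, every system has a solution, as one sees by solving for $w_1,w_2,\dots$ in turn. A general such system has finitely many solutions, by a dimension count. So the solvable systems form a hypersurface. Its equation, the resultant, is homogeneous in the coefficients of each equation, and has positive degree in those of the last one.

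Hence $Z_I$ is the zero locus in $\ol A_{i_1}$ of a section of an ample line bundle. By Lemma \ref{traces}, the same is true of $\ol A_i\cap\bigcup_IZ_I$ in $\ol A_i$, so its complement in $\ol A_i$ is affine. Removing $|D_i|$ shows that $U\cap A_i$ is affine. Thus $U$ is a finite union of closed affine subsets.
\end{proof}

\subsection{The complement}

We show that the part of $Y_I$ over $X$ is finite over $X$ and affine over $\PP^{q-1}$.

\begin{lemma}[Finiteness]\label{finite}
For general $\theta_1,\dots,\theta_d$, every $Y_I$ is finite over $\ol X$.
\end{lemma}
\begin{proof}
For $x\in\ol X$, let $R_I(x)\subset\PP^q$ be the closed set of values of $w_k$ in the solutions of (C1) and (C2). We prove by induction on $k$ both the lemma and the bound $\dim R_I(x)\leq 1$ for all $x$. Both are constructible conditions on the $\theta_i$.

If $k=1$, then $R_I(x)$ is finite. Let $k>1$, and write $I=(I',i)$. If $x\notin\ol A_i$, then ($\Psi$1) gives $\dim R_I(x)\leq\dim R_{I'}(x)\leq1$. Suppose that $x\in\ol A_i$ and $w\in R_I(x)$. By ($\Psi$2), either $v_i(x,w)=0$ or $(x,[v_i(x,w)])\in Y_{I'}$. By induction, the vector $v_i(x,w)$ lies on one of finitely many lines through the origin. For each such line the corresponding $w$ form a closed subset of $\PP^q$. Setting one suitable entry of $v_i$ to zero cuts this subset down to the finite set $\{v_i(x,\cdot)=0\}$. So it has dimension at most $1$, and the bound is proved.

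Since the letters of $I$ are distinct, the sets $R_I(x)$ do not depend on $\theta_{i_k}$. Let $\Gamma$ be a one-dimensional component of $R_I(x)$. Forms of degree $N$ take independent values at $N+1$ points of $\Gamma$. So the condition $\theta_{i_k}(\Gamma)\subset T_x$ has codimension at least $N+1>\dim\ol X$. Thus, for general $\theta_{i_k}$, the set $R_I(x)\cap\theta_{i_k}^{-1}(T_x)$ is finite for every $x$. As $\Omega$ is finite over $\ol X\times\PP^q$, the fibers of $Y_I\to\ol X$ are finite.
\end{proof}

\begin{lemma}[Affineness over $\PP^{q-1}$]\label{affine}
For every word $I$, the variety $Y_I\cap(X\times\PP^{q-1})$ is affine over $\PP^{q-1}$.
\end{lemma}
\begin{proof}
We argue by induction on $k$. It suffices to treat the image of one irreducible component $S_0$ of $F_I$ that does not lie over the boundary.

Let $J_j$ be the locus where $(x,w_j)\in\Delta_{i_j}$; thus $J_1$ is everything. If $S_0\subset J_j$ for some $j\geq 2$, then the image of $S_0$ is a closed subset of $Y_{(i_j,\dots,i_k)}$, and induction applies. Assume that this is not the case.

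Let $W_j$ be the hyperplane class in the variable $w_j$. Pull back the base ideals of ($\Psi$3) through (C2) and (C3). They are non-zero on $S_0$. Let $S$ be the normalized blow-up of their product, with its morphism $\mu:S\to\ol X\times\PP^{q-1}$. On $S$ there are effective divisors $G_2,\dots,G_k$ with $|G_j|\subset J_j$ such that, with $G_{k+1}=0$, the line bundles
\[
K(H+W_j)-NW_{j-1}-G_j\qquad(2\leq j\leq k+1)
\]
are globally generated. Define effective divisors by
\[
G'_k=0,\qquad G'_{j-1}=G_j/N+\e G'_j.
\]
Then $|G'_j|\subset\bigcup_{l>j}J_l$. We claim that
\begin{equation}\label{small}
2\e H+W_{k+1}-W_j-G'_j\quad\text{is semiample for }1\leq j\leq k.
\end{equation}
For $j=k$ this holds because $\e(H+W_{k+1})-W_k$ is semiample. To pass from $j$ to $j-1$, add $\e$ times the class \eqref{small} to the semiample class $\e(H+W_j)-W_{j-1}-G_j/N$. The sum is
\[
(\e+2\e^2)H+\e W_{k+1}-W_{j-1}-G'_{j-1}.
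\]
Since $\e\leq 1/2$, the claim follows.

Put
\[
\phi_j=(2b)^{-j}\big(D_{i_j}-mG'_j\big)\qquad(1\leq j\leq k).
\]
These divisors are $\mu$-semiample, by \eqref{small} and because $W_j$ is globally generated. For a vertical curve $C\subset J_j$, \eqref{Di} and \eqref{small} give
\begin{equation}\label{positive}
(D_{i_j}-mG'_j)\cdot C\geq(H-mW_j-mG'_j)\cdot C\geq(1-2m\e)H\cdot C\geq\tfrac12H\cdot C.
\end{equation}
We check the conditions of Proposition \ref{criterion}.

\emph{Condition} (a). If the center of $\nu$ meets $S^\circ$, then $\nu(\phi_j)\leq 0=\nu(\phi_k)$ for all $j$. Otherwise $\nu(\phi_k)>0$.

\emph{Condition} (b). Let $\nu$ be centered over the boundary, and let $j$ maximize $\nu(\phi_j)$. Suppose that $j\geq 2$ and $\nu(G_j)=0$. Then
\[
\nu(D_{i_{j-1}}-mG'_{j-1})\geq\frac1b\nu(D_{i_j})-m\e\,\nu(G'_j)\geq\frac1b\nu(D_{i_j}-mG'_j).
\]
So $\nu(\phi_{j-1})\geq 2\nu(\phi_j)>\nu(\phi_j)$, which is impossible. Hence $j=1$ or $\nu(G_j)>0$. In both cases the center of $\nu$ lies in $J_j$, and \eqref{positive} applies.

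\emph{Condition} (c). Let $C\subset S^\circ$ be a vertical curve, and let $j$ be the largest index with $C\subset J_j$. Then $G'_j\cdot C\geq 0$ and $D_{i_j}\cdot C=0$. So \eqref{positive} forces $H\cdot C=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{layer}]
The open subset $U$ is affine by Lemma \ref{open}. Lemmas \ref{finite} and \ref{affine} give $\rho(Z_I\cap X)\leq q-1$ for every word $I$. So $\rho(X\setminus U)\leq q-1$ by (R3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Apply Proposition \ref{layer} successively. This gives closed subsets $X=X_0\supset\dots\supset X_q$ with affine differences and $\rho(X_j)\leq q-j$. The last one is affine by (R1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The variety $M_{g,n}$ is quasi-projective, so the result follows from Theorems \ref{C} and \ref{D}.
\end{proof}

\section{Cohomological dimension of $\M_{g,n}$}

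In this section the ground field is $\CC$ and $q=q_{g,n}$.

\begin{proof}[Proof of Theorem \ref{B}]
Siu \cite{Siu} proved that a closed Stein subspace of a complex space has a Stein open neighborhood. With the notation of Theorem \ref{A}, apply this to $X_j\setminus X_{j+1}$ inside $M_{g,n}\setminus X_{j+1}$. We obtain Stein open subsets $U_0,\dots,U_q$ whose union is $M_{g,n}$.

Write $\M_{g,n}=[\widetilde M/G]$, with $\widetilde M$ a manifold and $G$ a finite group. The preimage $\widetilde U_j$ of $U_j$ is Stein. By averaging, it has a $G$-invariant smooth strictly plurisubharmonic exhaustion function $f_j$. Extend $f_j$ by $+\infty$ outside $\widetilde U_j$. Let $\chi$ be a smooth probability density supported in $[-1,1]$, and put
\[
f(x)=\int\min_j\big(f_j(x)+t_j\big)\prod_j\chi(t_j)\,dt_j.
\]
This function is $G$-invariant and satisfies $f\geq\min_jf_j-1$.

Near a point $x$, the indices with $x\notin\widetilde U_j$ do not contribute, because $f_j$ tends to $+\infty$ at $x$. So locally $f$ is a smooth function $h$ of the remaining $f_j$, and $f$ is a smooth exhaustion function. The function $h$ is non-decreasing in each variable, and it increases by $t$ when every variable does. Hence
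\[
\partial_jh\geq 0,\qquad\sum_j\partial_jh=1,\qquad\sum_{j,l}\partial_j\partial_lh=0.
\]
The complex subspace of the tangent space on which the remaining $\partial f_j$ all agree has codimension at most $q$. On it, the complex Hessian of $f$ equals $\sum_j\partial_jh\cdot i\partial\ol\partial f_j$, which is positive definite. The vanishing theorem of Andreotti and Grauert \cite{AG}, or the Mayer--Vietoris spectral sequence of the $\widetilde U_j$, now gives $\cd(\M_{g,n})\leq q$.

The reverse inequality is known \cite{Mo,FPu}; we recall the argument. By \cite[Theorem A]{FPu}, a finite \'etale cover of $\M_g$ has non-zero rational cohomology in degree $4g-5$. So some local system of finite rank on $\M_g$ has non-zero cohomology in that degree.

The fibration $\M_{g,n+1}\to\M_{g,n}$ raises the top degree of non-vanishing for such local systems by $2$ if $n=0$, and by $1$ if $n>0$. To see this, let $\mathbb V$ be the local system of top cohomology groups of the fibers, and let $\mathbb L$ attain the top degree on the base. Apply the Leray spectral sequence to the pull-back of $\mathbb L\otimes\mathbb V^\vee$, noting that $\mathbb L$ is a direct summand of $\mathbb L\otimes\mathbb V^\vee\otimes\mathbb V$.

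Thus some local system on $\M_{g,n}$ has non-zero cohomology in degree at least $\dim\M_{g,n}+q$. Its holomorphic de Rham resolution shows that $\cd(\M_{g,n})\geq q$. Finally, a shorter affine stratification or a smaller Stein covering would lower the upper bound proved above.
\end{proof}

\begin{remark}
The bounds of \cite{Mo} for spaces of Abelian differentials improve accordingly. By the projective bundle formula of \cite[Appendix A]{Mo}, the projectivized Hodge bundle over $\M_{g,n}$ has Dolbeault cohomological dimension $q_{g,n}+g-1$. A projectivized stratum with marked zeros is closed in some $\M_{g,n'}$, so its Dolbeault cohomological dimension is at most $g-1$.
\end{remark}

\appendix

\section{General sections and affine morphisms}\label{app}

\subsection{Three standard lemmas}

\begin{lemma}[General sections]\label{general}
Let $P$ be a projective variety, $L$ an ample line bundle, and $A\subset P$ a closed subset with ideal $\mathcal I$. Let $T$ be a variety, and let $V\subset(P\setminus A)\times T$ be locally closed, with fibers $V_t$ of dimension at most $r$. For all large $m$ the following holds. Given $\sigma_1,\dots,\sigma_r\in H^0(mL)$, general sections $s_i\in\sigma_i+H^0(\mathcal I(mL))$ have finitely many common zeros on every $V_t$.
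\end{lemma}
\begin{proof}
For large $m$, the restriction of $H^0(\mathcal I(mL))$ to any irreducible curve not contained in $A$ has rank greater than $\dim T$. Indeed, take a section of a fixed globally generated twist of $\mathcal I$ that does not vanish on the curve, and multiply it by the sections of a high power of $L$.

So the $s_1$ that vanish on a positive-dimensional component of a given $V_t$ have codimension greater than $\dim T$. If $r>0$, a general $s_1$ therefore cuts every fiber down to dimension at most $r-1$. Repeat with $s_2,\dots,s_r$.
\end{proof}

Taking graphs, the lemma applies to the fibers of a morphism defined on a locally closed subset of $P\setminus A$. It also applies to finitely many families at once.

\begin{lemma}[Splitting a finite morphism]\label{split}
Let $T$ be normal and irreducible. Let $Y\to T$ be finite, with every component of $Y$ dominating $T$. Then there is a normal irreducible cover $T'\to T$ such that $Y\times_TT'$ is a finite union of sections, as a set. Moreover, a finite group acts on $T'$ over $T$, transitively on the fibers.
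\end{lemma}
\begin{proof}
Normalize $T$ in a finite normal field extension that contains the function fields of the components of $Y$. The automorphism group of the extension acts transitively on the fibers of $T'\to T$. Each component of $Y$ is the image of a $T$-morphism from $T'$, and the translates of these morphisms are the required sections.
\end{proof}

\begin{lemma}[Base loci]\label{moving}
Let $f:S\to T$ be a morphism of projective varieties, $H$ an ample line bundle on $T$, and $L$ a line bundle on $S$. Suppose that $L$ is $f$-generated over an open subset $T^\circ$; this always holds if $f$ is finite over $T^\circ$. Then, for large $m$, the line bundle $L+mH$ has no base point over $T^\circ$.
\end{lemma}
\begin{proof}
The sheaf $f_*L\otimes\Oc(mH)$ is globally generated for large $m$, and $f^*f_*L\to L$ is surjective over $T^\circ$.
\end{proof}

\subsection{A criterion for affineness}

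Let $\ol X$ be a projective variety with an ample class $H$, and let $X\subset\ol X$ be open. Let $S$ be a normal irreducible projective variety with a morphism
\[
\mu=(\pi,z):S\to\ol X\times\PP^r,
\]
such that $S^\circ=\pi^{-1}(X)$ is non-empty. A curve is \emph{vertical} if $z$ contracts it. A divisor is \emph{$\mu$-semiample} if some positive multiple of it is Cartier and $\mu$-generated.

\begin{proposition}[Maxima of divisors]\label{criterion}
Let $\phi_1,\dots,\phi_k$ be $\mu$-semiample divisors on $S$. For a valuation $\nu$, put $\phi(\nu)=\max_j\nu(\phi_j)$. Assume the following.
\begin{itemize}
\item[(a)] $\phi(\nu)=0$ if the center of $\nu$ meets $S^\circ$, and $\phi(\nu)>0$ otherwise.
\item[(b)] There is $c>0$ such that, whenever $\nu(\phi_j)=\phi(\nu)>0$, every vertical curve $C$ in the center of $\nu$ satisfies $\phi_j\cdot C\geq c\,H\cdot C$.
\item[(c)] Every vertical curve $C\subset S^\circ$ satisfies $H\cdot C=0$.
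\end{itemize}
Then the closed subset $\mu(S^\circ)$ of $X\times\PP^r$ is affine over $\PP^r$.
\end{proposition}
\begin{proof}
After a common rescaling, the $\phi_j$ are Cartier and $\mu$-generated. Let $S'\to S$ be the normalized blow-up of the fractional ideal $\sum_j\Oc(\phi_j)$. On $S'$ this ideal generates an invertible sheaf $\Oc(D)$. It is generated relative to $\ol X\times\PP^r$, and $\nu(D)=\phi(\nu)$ for all $\nu$. By (a), the divisor $D$ is effective and $|D|$ is the preimage of $\ol X\setminus X$.

Let $C\subset|D|$ be a vertical curve. Choose $\nu$ with center $C$ on $S'$, and choose $j$ with $\nu(\phi_j)=\phi(\nu)$. The effective divisor $D-\phi_j$ does not contain $C$. So (b) and the projection formula give
\begin{equation}\label{last}
D\cdot C\geq\phi_j\cdot C\geq c\,H\cdot C.
\end{equation}

Let $S'\to S''$ be the morphism with connected fibers defined by $D$ over $\ol X\times\PP^r$, with $S''$ normal. Then $D$ is the pull-back of a relatively ample effective divisor $D''$. The open subset $S''\setminus|D''|$ is the preimage of $X$. It is both proper and affine over $X\times\PP^r$, so it is a cover of $\mu(S^\circ)$.

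Let $\Phi$ be a fiber of $S''\to\PP^r$. For large $m$, the class $D''+mH$ is ample on $\Phi$. By \eqref{last}, the class $D''-cH$ is nef on $\Phi\cap|D''|$. So $D''$ is ample on $\Phi\cap|D''|$. By (c), there is no complete curve in $\Phi\setminus|D''|$.

Hence every irreducible closed subset $V\subset\Phi$ of positive dimension either lies in $|D''|$ or meets it in a non-zero effective divisor. In both cases $(D'')^{\dim V}\cdot V>0$. By the Nakai--Moishezon criterion, $D''$ is ample on every $\Phi$, and so it is relatively ample over $\PP^r$. Thus $S''\setminus|D''|$ is affine over $\PP^r$. By Chevalley's theorem, so is $\mu(S^\circ)$.
\end{proof}

\end{document}
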